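\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Cstar}{$C^\ast$}
\newcommand{\wtimes}{\mathbin{\bar\otimes}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
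\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{\huge Bernoulli shifts in central sequence algebras and weak containment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Ab\'ert and Weiss, every free measure preserving action of a countably infinite group weakly contains the Bernoulli shifts. We prove the corresponding statement for the hyperfinite $\II_1$ factor $R$: every outer action of a countable group $\Gamma$ on $R$ weakly contains the noncommutative Bernoulli shift on $R^{\otimes\Gamma}$, and is weakly equivalent to its tensor product with it. For amenable groups this follows from Ocneanu's classification. Here $\Gamma$ is arbitrary. More generally, an action on a McDuff factor of any type is centrally free if and only if the Bernoulli shift embeds equivariantly into the asymptotic centralizer. We characterize in the same way the strongly outer actions on unital simple separable nuclear $\Z$-stable \Cstar-algebras with traces, with no restriction on the trace simplex or on the action induced on it. An example shows that the theorem fails for outer actions on general $\II_1$ factors.
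\end{abstract}

\section{Introduction}

Much of what is known about group actions on operator algebras comes from finding a well understood action inside the algebra of \emph{central sequences}. Connes classified the automorphisms of the hyperfinite $\II_1$ factor $R$ by constructing Rokhlin towers there \cite{Con75}. Ocneanu extended the construction to all countable \emph{amenable} groups, and deduced that such a group has a unique outer action on $R$ up to cocycle conjugacy \cite{Ocn85}. Tracial versions of the same towers are a basic tool for actions on simple nuclear \Cstar-algebras, see \cite{MS14}, \cite{GHV22}.

For a non-amenable group the towers do not exist and uniqueness fails \cite{Jon83}. In fact the outer actions on $R$ cannot even be classified by countable structures \cite{BV15}, see also \cite{KLP10}. In ergodic theory, where the situation is similar, one compares actions by Kechris' coarser relation of \emph{weak containment} \cite{Kec10}, \cite{BK20}. The substitute for the Rokhlin lemma is then the theorem of Ab\'ert and Weiss \cite{AW13}: every free measure preserving action of a countably infinite group weakly contains all Bernoulli shifts. Tucker-Drob \cite{TD15} showed that it is even weakly equivalent to its product with a Bernoulli shift. So the free actions of a given group, however many they are, have a least element.

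The problem we address is whether the same holds on $R$. That is, \emph{does every outer action of a countable group on $R$ weakly contain the noncommutative Bernoulli shift?} For amenable groups the answer is yes by \cite{Ocn85}. For non-amenable groups we know of no answer in the literature. The proof of \cite{AW13} colours the points of the space at random, and a factor has no points to colour. What is needed is a matrix algebra that almost \emph{commutes} with its translates, and outerness does not visibly provide one.

The closest earlier results are due to Popa. He obtains commutative Bernoulli shifts inside an ultraproduct of maximal abelian subalgebras, provided the group normalizes it and acts freely on it \cite[Thm.\ 0.3]{Pop14}. In the absence of an invariant abelian subalgebra, his technique yields translates that are \emph{freely} independent \cite[Thm.\ 0.1]{Pop14}, \cite{Pop21}. On the purely infinite side, Gabe and Szab\'o show, without amenability, that outer actions on Kirchberg algebras are isometrically shift-absorbing \cite{GS24}. See also \cite[Sec.\ 4]{Shades}, where the Ab\'ert--Weiss theorem is compared with results on the hyperlinearity of wreath products.

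In this article we answer the question affirmatively for \emph{every countable group} (Theorem \ref{thm:AW}). We obtain the Bernoulli shift inside the central sequences, so the analogue of Tucker-Drob's theorem holds as well. Hyperfiniteness is not essential: the embedding exists for every centrally free action on a McDuff factor, of any type, and characterizes central freeness (Theorem \ref{thm:factors}). It also exists, uniformly over all traces, for strongly outer actions on unital simple separable nuclear $\Z$-stable \Cstar-algebras (Theorem \ref{thm:cstar}). For amenable groups, statements of this kind belong to an extensive theory, see \cite{Ocn85}, \cite{SW24}, \cite{GHV22} and the recent \cite{Class}, and we claim no novelty in that case.

The construction uses many commuting copies of the action, which central sequences supply. In Section \ref{sec:sparse} we multiply projections from different copies to get a projection of small trace whose overlap with its translates is much smaller still. In Section \ref{sec:commuting} we take any matrix algebra and replace it, under such a projection, by a fresh copy. This reduces the commutators with its translates, and by iterating we make them vanish. The probabilistic idea behind the iteration is classical. It is the rule of reading off the first arrival among many sparse independent trials, as in min-wise hashing \cite{Bro97}. Sparse sets play a related role in Fr\k{a}czyk's infinitesimal containment \cite{Fra25}.

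Sections \ref{sec:factors} and \ref{sec:cstar} verify the hypotheses of the construction for factors and for \Cstar-algebras respectively. The second case requires a gluing argument over the trace simplex, in the spirit of \cite{CETWW21}, which has to be carried out with partitions of unity that are not invariant. In Section \ref{sec:weak} we draw the consequences for weak containment, crossed products and subfactors. In Section \ref{sec:example} we exhibit an outer action of $\FF_2$ on a $\II_1$ factor that weakly contains no Bernoulli shift with non-trivial hyperfinite base.

As for notation, $\Gamma$ is a countable group with unit $e$ and $\omega$ is a free ultrafilter on $\NN$. Subalgebras contain the unit of the ambient algebra. We write $M_k$ for the $k\times k$ matrices and $\tr$ for their normalized trace. A \emph{symmetry} is a self-adjoint unitary. Recall that two anticommuting symmetries generate a copy of $M_2$.

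\section{Central sequence algebras}\label{sec:central}

\begin{definition}
Let $P$ be a UHF algebra or a tracial von Neumann algebra, and let $P^{\otimes\Gamma}$ be the corresponding \Cstar- or von Neumann tensor product of copies of $P$ indexed by $\Gamma$. The \textbf{Bernoulli shift} with base $P$ is the action $\beta$ of $\Gamma$ on $P^{\otimes\Gamma}$ such that $\beta_g$ sends the copy with index $h$ identically onto the copy with index $gh$.
\end{definition}

The following notion allows us to treat factors and \Cstar-algebras together.

\begin{definition}\label{def:saturated}
A \textbf{tracial $\Gamma$-algebra} $(\Q,T,\alpha)$ consists of a unital \Cstar-algebra $\Q$, an action $\alpha$ of $\Gamma$ on $\Q$, and a non-empty set $T$ of tracial states such that
$$\|x\|_2 := \sup_{\tau\in T}\tau(x^*x)^{1/2}$$
is a norm. We call it \textbf{saturated} if the following holds. Let $f_1,f_2,\ldots$ be *-polynomials, with coefficients in $\Q$, in finitely many variables $x=(x_1,\ldots,x_d)$ and their translates $\alpha_g(x_i)$. Suppose that for every $m$ there is a tuple of contractions $x$ in $\Q$ with $\max_{j\leq m}\|f_j(x)\|_2<1/m$. Then there is a tuple of contractions $x$ in $\Q$ with $f_j(x)=0$ for all $j$.
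\end{definition}

\begin{example}\label{ex:factor}(\textbf{Factors}).
Let $M$ be a factor with separable predual. A bounded sequence $(x_n)$ in $M$ is \emph{centralizing} if $\lim_\omega\|x_n\psi-\psi x_n\|=0$ for all $\psi\in M_*$. The quotient of the algebra of centralizing sequences by those that tend to $0$ *-strongly along $\omega$ is the \emph{asymptotic centralizer} $M_\omega$, see \cite{Con75}, \cite[Ch.\ 5]{Ocn85}. It is a von Neumann algebra with a faithful normal trace $\tau((x_n)) = \lim_\omega\varphi(x_n)$, where $\varphi$ is any normal state on $M$. If $M$ is of type $\II_1$, then $M_\omega = M'\cap M^\omega$. An action $\alpha$ on $M$ acts entrywise on $M_\omega$ and gives a tracial $\Gamma$-algebra $(M_\omega,\{\tau\},\alpha)$.
\end{example}

\begin{example}\label{ex:cstar}(\textbf{\Cstar-algebras}).
Let $A$ be a unital simple separable \Cstar-algebra whose set $T(A)$ of tracial states is non-empty. Put $\|a\|_{2,T(A)} := \sup_{\tau\in T(A)}\tau(a^*a)^{1/2}$. The \emph{uniform tracial ultrapower} $A^\omega$ is the quotient of $\ell^\infty(\NN,A)$ by the sequences with $\lim_\omega\|a_n\|_{2,T(A)}=0$. Let $T_\omega$ be the set of \emph{limit traces} $(a_n)\mapsto\lim_\omega\tau_n(a_n)$, where $\tau_n\in T(A)$. For a bounded sequence of self-adjoint elements $h=(h_n)$ we have
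\begin{equation}\label{eq:limittraces}
\sup_{\tau\in T_\omega}\tau(h) = \lim_{n\to\omega}\ \sup_{\tau\in T(A)}\tau(h_n).
\end{equation}
An action $\alpha$ on $A$ acts entrywise on $A^\omega$ and gives a tracial $\Gamma$-algebra $(A'\cap A^\omega,T_\omega,\alpha)$.
\end{example}

\begin{lemma}\label{lem:saturated}
The tracial $\Gamma$-algebras of Examples \ref{ex:factor} and \ref{ex:cstar} are saturated.
\end{lemma}

\begin{proof}
We use Kirchberg's $\varepsilon$-test \cite[Lem.\ 3.1]{KR14}, which reads as follows. Let $X$ be a set and let $t_{j,n}:X\to[0,\infty)$, $j,n\in\NN$. Suppose that for every $m$ some sequence $(x_n)$ in $X$ satisfies $\lim_\omega t_{j,n}(x_n)<1/m$ for $j\leq m$. Then some sequence satisfies $\lim_\omega t_{j,n}(x_n)=0$ for all $j$.

Let $X$ be the set of $d$-tuples of contractions in $M$, respectively in $A$. Representing the coefficients of $f_j$ by bounded sequences, we get polynomials $f_{j,n}$. For $M$, fix a faithful normal state $\varphi$ and a dense sequence $(\psi_j)$ in $M_*$, and use the test functions
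$$\varphi(f_{j,n}(x)^*f_{j,n}(x))^{1/2},\qquad \|x_i\psi_j-\psi_jx_i\|.$$
For $A$, fix a dense sequence $(a_j)$ and use $\|f_{j,n}(x)\|_{2,T(A)}$ and $\|[x_i,a_j]\|_{2,T(A)}$. In both cases the tests of the second kind force the resulting sequence to define a tuple $x$ in $\Q$. Those of the first kind then give $\|f_j(x)\|_2=0$.
\end{proof}

\section{Sparse projections}\label{sec:sparse}

Let $(\Q,T,\alpha)$ be a tracial $\Gamma$-algebra. We shall often use two elementary identities, valid for any tracial state $\tau$ on any unital \Cstar-algebra. If $s$ commutes with a copy of $M_k$, then $x\mapsto\tau(sx)$ is a tracial functional on $M_k$, so
\begin{equation}\label{eq:indep}
\tau(sx)=\tau(s)\tr(x),\qquad x\in M_k.
\end{equation}
If two projections $p,q$ commute with $b$, then
\begin{equation}\label{eq:twoproj}
\tau(bpq)=\tau(bpqp)=\tau(bqp),
\end{equation}
and for $b\geq0$ this number lies between $0$ and $\tau(bp)$.

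\begin{definition}
Let $S\subset\Q$ be a \Cstar-subalgebra. A \textbf{$k$-projection over $S$} is a minimal projection of a copy of $M_k$ contained in $S'\cap\Q$.
\end{definition}

If $S$ is $\alpha$-invariant, then the translates of a $k$-projection over $S$ are again $k$-projections over $S$. Since $\Gamma$ is countable, every separable subalgebra is contained in an invariant separable one.

\begin{definition}\label{def:displacing}
We say that $(\Q,T,\alpha)$ is
\begin{itemize}
\item[$(i)$] \textbf{McDuff} if $S'\cap\Q$ contains a copy of $M_2$ for every separable $S\subset\Q$;
\item[$(ii)$] \textbf{displacing} if for every $g\neq e$ there are an integer $k_g\geq2$ and $c_g>0$ with the following property. For every invariant separable $S\subset\Q$ and every positive $b\in S$, there is a $k_g$-projection $p$ over $S$ such that
\begin{equation}\label{eq:displace}
\tau\big(b\,(\alpha_g(p)-p)^2\big)\geq c_g\,\tau(b),\qquad\tau\in T.
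\end{equation}
\end{itemize}
\end{definition}

The constants $c_g$ may be very small. The next proposition amplifies them.

\begin{proposition}\label{prop:sparse}
Assume that $(\Q,T,\alpha)$ is displacing. Let $F\subset\Gamma\smallsetminus\{e\}$ be finite and let $\eta>0$. Then there is an integer $k$, depending only on $F$ and $\eta$, such that over every separable $S\subset\Q$ there is a $k$-projection $p$ with
$$\tau(p\,\alpha_g(p))\leq\eta/k,\qquad g\in F,\ \tau\in T.$$
\end{proposition}

\begin{proof}
Expanding the square and using (\ref{eq:indep}) and (\ref{eq:twoproj}), we can rewrite (\ref{eq:displace}) as
\begin{equation}\label{eq:contract}
\tau(b\,p\,\alpha_g(p))\leq r_g\,\tau(b)/k_g,\qquad r_g:=1-c_gk_g/2.
\end{equation}
Here $r_g<1$, and $r_g\geq0$ as one sees from $b=1$. For an $n$-projection $P$ over $S$ and $h\in F$, put
$$\lambda_h(P):=n\,\sup_{\tau\in T}\tau(P\alpha_h(P)).$$

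Fix $g\in F$. Let $S_1$ be an invariant separable subalgebra containing $S$ and the copy of $M_n$ to which $P$ belongs. The elements $b_h:=P\alpha_h(P)P$ are positive and lie in $S_1$. Choose a $k_g$-projection $p$ over $S_1$ that satisfies (\ref{eq:contract}) for $b=b_g$. Then $Pp$ is an $nk_g$-projection over $S$. Since $p$ and $\alpha_h(p)$ commute with $S_1$,
$$\tau(Pp\,\alpha_h(Pp))=\tau(b_h\,p\,\alpha_h(p)).$$
The right hand side is at most $\tau(b_hp)=\tau(b_h)/k_g$ for every $h$, and at most $r_g\tau(b_g)/k_g$ for $h=g$. Hence
$$\lambda_h(Pp)\leq\lambda_h(P)\quad(h\in F),\qquad\lambda_g(Pp)\leq r_g\,\lambda_g(P).$$

Start from $P=1$, for which $\lambda_h(P)=1$. Choose $m$ with $r_g^m\leq\eta$ for all $g\in F$, and perform the above step $m$ times for each $g\in F$. The result is the required projection, with $k=\prod_{g\in F}k_g^m$.
\end{proof}

\section{Commuting translates of a matrix algebra}\label{sec:commuting}

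For a tracial state $\tau$ write $\|x\|_{1,\tau}:=\tau(|x|)$ and $\|x\|_{2,\tau}:=\tau(x^*x)^{1/2}$. For a unital *-homomorphism $\phi:M_2\to\Q$ and $g\in\Gamma$, define
$$D_g(\phi):=\sup\big\{\|[\phi(x),\alpha_g(\phi(y))]\|_{1,\tau}\ :\ \|x\|,\|y\|\leq1,\ \tau\in T\big\}\leq2.$$
We use the $1$-norm because in this norm the gain and the error in the next lemma are both proportional to $1/k$.

\begin{lemma}\label{lem:overwrite}
Let $\phi,\psi:M_2\to\Q$ be unital *-homomorphisms such that $\psi(M_2)$ commutes with all translates of $\phi(M_2)$. Let $p$ be a $k$-projection over an invariant subalgebra $S$ that contains $\phi(M_2)$ and $\psi(M_2)$. Then
$$\phi'(x):=p\,\psi(x)+(1-p)\,\phi(x)$$
is a unital *-homomorphism. If $\tau(p\,\alpha_g(p))\leq\eta/k$ for all $\tau\in T$, then
$$D_g(\phi')\leq\Big(1-\frac1k\Big)D_g(\phi)+\frac{8\sqrt\eta}{k}.$$
\end{lemma}

\begin{proof}
The first statement holds because $p$ commutes with the ranges of $\phi$ and $\psi$. For the second, fix $\tau\in T$ and contractions $x,y\in M_2$, and set
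$$u:=\phi(x),\quad v:=\alpha_g(\phi(y)),\quad u_1:=\psi(x),\quad v_1:=\alpha_g(\psi(y)),\quad q:=\alpha_g(p).$$
The projections $p,q$ commute with $u,v,u_1,v_1$. Moreover $u_1v=vu_1$ and $uv_1=v_1u$. Multiplying out, we get
\begin{align*}
[\phi'(x),\alpha_g(\phi'(y))]&=[\,pu_1+(1-p)u,\ qv_1+(1-q)v\,]\\
&=(1-p)(1-q)\,[u,v]+pq\,u_1v_1-qp\,v_1u_1\\
&\qquad+(pq-qp)(vu-u_1v-uv_1).
\end{align*}
The element $w:=[u,v]$ lies in $S$. So by (\ref{eq:indep}),
$$\|(1-p)(1-q)w\|_{1,\tau}\leq\|(1-p)w\|_{1,\tau}=\tau((1-p)|w|)=\Big(1-\frac1k\Big)\|w\|_{1,\tau}.$$
The rest of the expansion is a sum of eight terms, each equal to $pq$ or $qp$ times a contraction. By H\"older's inequality,
$$\|qp\|_{1,\tau}=\|pq\|_{1,\tau}\leq\|p\|_{2,\tau}\,\|pq\|_{2,\tau}\leq\Big(\frac1k\Big)^{1/2}\Big(\frac\eta k\Big)^{1/2}=\frac{\sqrt\eta}{k},$$
and the estimate follows.
\end{proof}

\begin{theorem}\label{thm:abstract}
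Let $(\Q,T,\alpha)$ be a saturated, McDuff and displacing tracial $\Gamma$-algebra. For every separable $S\subset\Q$ there is a unital *-homomorphism
$$\pi:(M_{2^\infty})^{\otimes\Gamma}\to S'\cap\Q\qquad\text{with}\qquad\pi\circ\beta_g=\alpha_g\circ\pi,\quad g\in\Gamma.$$
\end{theorem}

\begin{proof}
We may assume that $S$ is invariant. Fix a finite set $F\subset\Gamma\smallsetminus\{e\}$ and $\eta>0$, and let $k$ be given by Proposition \ref{prop:sparse}. By the McDuff property there is a unital *-homomorphism $\phi_0:M_2\to S'\cap\Q$.

Given $\phi_n:M_2\to S'\cap\Q$, choose $\psi$ whose range commutes with $S$ and with all translates of $\phi_n(M_2)$. Then choose a $k$-projection $p$ as in Proposition \ref{prop:sparse} over an invariant separable subalgebra containing $S$, $\phi_n(M_2)$ and $\psi(M_2)$. Lemma \ref{lem:overwrite} provides $\phi_{n+1}:M_2\to S'\cap\Q$. Since $k$ is the same at each step, induction gives
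$$D_g(\phi_n)\leq2\Big(1-\frac1k\Big)^n+8\sqrt\eta,\qquad g\in F.$$
We have $\|z\|_{2,\tau}^2\leq\|z\|\,\|z\|_{1,\tau}$ for all $z$. Hence $S'\cap\Q$ contains anticommuting symmetries $x_1,x_2$ for which $\|[x_i,\alpha_g(x_j)]\|_2$ is as small as we wish for $g\in F$ and $i,j\in\{1,2\}$.

Now apply saturation to the polynomials
$$x_i-x_i^*,\quad x_i^2-1,\quad x_1x_2+x_2x_1,\quad[x_i,s],\quad[x_i,\alpha_g(x_j)],$$
where $s$ runs over a countable dense subset of $S$ and $g\neq e$. We obtain a copy $K_1\subset S'\cap\Q$ of $M_2$ that commutes with $\alpha_g(K_1)$ for all $g\neq e$. Thus the algebras $\alpha_g(K_1)$, $g\in\Gamma$, commute with each other and with $S$.

Repeat the argument with $S$ replaced by the algebra generated by $S$ and the translates of $K_1$, and so on. This yields mutually commuting copies $\alpha_g(K_n)$ of $M_2$ in $S'\cap\Q$, indexed by $g\in\Gamma$ and $n\in\NN$. They define $\pi$.
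\end{proof}

\begin{remark}\label{rmk:uniquetrace}
A UHF algebra is simple and has a unique tracial state. So $\pi$ is injective, and every $\tau\in T$ restricts to the product trace on its range. Statistical independence of the translates is therefore automatic, even when $\tau$ is not invariant.
\end{remark}

\section{The case of McDuff factors}\label{sec:factors}

Let $M$ be a factor with separable predual. It is a \textbf{McDuff factor} if $M\cong M\wtimes R$. An action $\alpha$ of $\Gamma$ on $M$ is \textbf{centrally free} if $\alpha_g$ acts non-trivially on $M_\omega$ for every $g\neq e$. An action on $R$ is centrally free if and only if it is \textbf{outer}, i.e., no $\alpha_g$ with $g\neq e$ is inner. This is due to Connes \cite{Con75}, and the non-trivial implication also follows from Lemma \ref{lem:local} below.

The commuting copies that we need come from Ocneanu's fast reindexation trick.

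\begin{lemma}\label{lem:reindex}\emph{\cite[Sec.\ 5.3]{Ocn85}.}
Let $N,S\subset M_\omega$ be $\alpha$-invariant von Neumann subalgebras with separable predual. Then there is an equivariant normal embedding $\Phi:N\to S'\cap M_\omega$ such that
$$\tau(s\,\Phi(x))=\tau(s)\,\tau(x),\qquad s\in S,\ x\in N.$$
\end{lemma}

\begin{theorem}\label{thm:factors}
Let $M$ be a McDuff factor with separable predual, and let $\alpha$ be an action of a countable group $\Gamma$ on $M$. The following are equivalent.
\begin{itemize}
\item[$(1)$] The action $\alpha$ is centrally free.
\item[$(2)$] For every von Neumann subalgebra $S\subset M_\omega$ with separable predual, there is an equivariant normal embedding of $(R^{\otimes\Gamma},\beta)$ into $(M_\omega,\alpha)$ whose range commutes with $S$.
\end{itemize}
\end{theorem}

\begin{proof}
Since $\beta_g\neq\id$ for $g\neq e$, $(2)$ implies $(1)$.

Assume $(1)$. The successive copies of $M_2$ in the second tensor factor of $M\wtimes R$ define a copy of $M_2$ in $M_\omega$. By Lemma \ref{lem:reindex} it can be moved into the commutant of any separable subalgebra. So $(M_\omega,\{\tau\},\alpha)$ is McDuff.

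We check that it is displacing. Let $g\neq e$. A von Neumann algebra is generated by its symmetries, so there is a symmetry $a\in M_\omega$ with $\alpha_g(a)\neq a$. Choose anticommuting symmetries $X,Z\in M_\omega$ that commute with $a$. The symmetries $Z$ and $aZ$ both anticommute with $X$. They are not both fixed by $\alpha_g$, because their product is $a$. Hence some copy $K\subset M_\omega$ of $M_2$ has a minimal projection $p_0$ with
$$c_g:=\tau((\alpha_g(p_0)-p_0)^2)>0.$$
Given an invariant separable $S$, apply Lemma \ref{lem:reindex} to its weak closure and to the von Neumann algebra $N$ generated by the translates of $K$. Then $p:=\Phi(p_0)$ is a $2$-projection over $S$, and (\ref{eq:displace}) holds with equality for all $b\in S$.

By Lemma \ref{lem:saturated} we can now apply Theorem \ref{thm:abstract} to a weakly dense separable \Cstar-subalgebra of the algebra in $(2)$. The resulting homomorphism preserves the trace by Remark \ref{rmk:uniquetrace}. It therefore extends to a normal embedding of the weak closure $R^{\otimes\Gamma}$.
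\end{proof}

The algebra $R^{\otimes\Gamma}$ contains the classical Bernoulli shift $L^\infty([0,1]^\Gamma)$. So every measurable construction that can be made in the latter can also be made in $M_\omega$. Here is one instance.

\begin{corollary}
Let $\alpha$ be a centrally free action on a McDuff factor $M$ with separable predual, and let $F=F^{-1}\subset\Gamma\smallsetminus\{e\}$ have $d$ elements. Then there are projections $p_0,\ldots,p_d\in M_\omega$ with sum $1$, all of whose translates commute, such that $p_i\,\alpha_g(p_i)=0$ for all $i$ and all $g\in F$.
\end{corollary}

\begin{proof}
The shift on $[0,1]^\Gamma$ is free on a conull invariant Borel set. On this set, joining $x$ to $gx$ for $g\in F$ defines a Borel graph of degree $d$. A Borel graph of degree at most $d$ has a proper Borel colouring with $d+1$ colours \cite{KST99}. Take for $p_i$ the images of the colour classes.
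\end{proof}

\section{The case of nuclear \Cstar-algebras}\label{sec:cstar}

In this section $A$ is a unital simple separable nuclear \Cstar-algebra with $T(A)\neq\emptyset$. We assume that $A$ is \textbf{uniformly McDuff}, meaning that $A'\cap A^\omega$ contains a copy of $M_2$. This holds whenever $A$ absorbs the Jiang--Su algebra $\Z$, see \cite[Sec.\ 2]{CETWW21}. In particular $A$ is infinite-dimensional. Moreover,
\begin{equation}\label{eq:mcduffA}
S'\cap A^\omega\text{ contains a copy of }M_2\text{ for every separable }S\subset A^\omega.
\end{equation}
To see this, represent the generators of $M_2\subset A'\cap A^\omega$, and a dense sequence in $S$, by sequences in $A$. For each $n$, choose an index at which the entries of the generators satisfy their relations, and commute with the $n$-th entries of the first $n$ elements of $S$, up to $1/n$ in $\|\cdot\|_{2,T(A)}$. The chosen entries define the required copy.

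\begin{definition}\cite{MS14}, \cite{GHV22}.
An automorphism $\theta$ of $A$ is \textbf{strongly outer} if, for every $\theta$-invariant $\tau\in T(A)$, its extension to $\pi_\tau(A)''$ is not inner. An action $\alpha$ is strongly outer if $\alpha_g$ is so for all $g\neq e$.
\end{definition}

\begin{theorem}\label{thm:cstar}
Let $A$ be as above, and let $\alpha$ be an action of a countable group $\Gamma$ on $A$. The following are equivalent.
\begin{itemize}
\item[$(1)$] The action $\alpha$ is strongly outer.
\item[$(2)$] For every separable $S\subset A'\cap A^\omega$, there is an equivariant unital embedding of $((M_{2^\infty})^{\otimes\Gamma},\beta)$ into $(A'\cap A^\omega,\alpha)$ whose range commutes with $S$.
\end{itemize}
\end{theorem}

The main task is to find a \emph{single} projection that is displaced in \emph{all} traces. We first work in one trace, by a convexity argument that goes back to \cite{Con75}. Recall that an automorphism $\theta$ of a von Neumann algebra $M$ is \emph{properly outer} if $y=0$ is the only element of $M$ with $xy=y\theta(x)$ for all $x\in M$.

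\begin{lemma}\label{lem:local}
Let $M$ be an injective von Neumann algebra of type $\II_1$ with separable predual. Let $\theta\in\Aut(M)$ be properly outer, and let $\varphi$ be a normal positive functional on $M$. Then there are symmetries $u_n\in M$ such that $[u_n,x]\to0$ strongly for all $x\in M$ and
$$\varphi((\theta(u_n)-u_n)^2)\geq\varphi(1),\qquad n\in\NN.$$
\end{lemma}

\begin{proof}
We may assume $\varphi\neq0$. By Connes' theorem \cite{Con76}, \cite[Ch.\ XVI]{Tak03}, we have $M\cong C\wtimes R$, where $C$ is the center of $M$ and $R$ is the infinite tensor product of copies of $M_2$. Let $K_n$ be the product of the first $n$ copies. Let $\G_n$ be the group generated by the symmetries of $C$ and the Pauli matrices in the remaining copies. It generates $K_n'\cap M$, and each of its elements is a scalar multiple of a symmetry in $\G_n$. It suffices to find $u_n$ in $\G_n$.

Suppose that no symmetry in $\G_n$ satisfies the inequality. Then
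$$\re\varphi(u^*\theta(u))>\varphi(1)/2,\qquad u\in\G_n.$$
The weakly closed convex hull of the elements $u^*\theta(u)$ is invariant under the maps $y\mapsto u^*y\theta(u)$, $u\in\G_n$. These maps are isometric for the $2$-norm of a faithful normal trace on $M$, so they fix the unique element $y$ of minimal norm in the hull. Thus $xy=y\theta(x)$ for all $x\in K_n'\cap M$, and $y\neq0$ because $\re\varphi(y)\geq\varphi(1)/2$.

Let $(f_{ij})$ be matrix units of $K_n$, and put $y_{rs}:=\sum_if_{ir}\,y\,\theta(f_{si})$. Then $xy_{rs}=y_{rs}\theta(x)$ for $x\in K_n$ and for $x\in K_n'\cap M$, hence for all $x\in M$. By proper outerness every $y_{rs}$ vanishes. But $y=\sum_{r,s}f_{rr}\,y_{rs}\,\theta(f_{rs})$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:average}
Let $\theta\in\Aut(A)$ be strongly outer. Let $\F\subset A$ be finite, let $b\in A$ be positive, and let $\delta>0$. Then there are a power $l$ of $2$ and self-adjoint contractions $a_1,\ldots,a_l\in A$ such that
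\begin{itemize}
\item[$(i)$] $\|[a_j,f]\|\leq\delta$ and $\|[(1-a_j^2)^{1/2},f]\|\leq\delta$ for all $j$ and all $f\in\F$;
\item[$(ii)$] $\frac1l\sum_j\tau\big(b\,(\theta(a_j)-a_j)^2\big)\geq\tau(b)-\delta$ for all $\tau\in T(A)$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\tau\in T(A)$ and put
$$\sigma:=\tfrac13\sum_{n\in\ZZ}2^{-|n|}\,\tau\circ\theta^n,\qquad M:=\pi_\sigma(A)''.$$
The trace $\sigma$ is faithful because $A$ is simple. The algebra $M$ is injective because $A$ is nuclear, and it is of type $\II_1$ because $A$ has no finite-dimensional representations. Since $\frac12\sigma\leq\sigma\circ\theta\leq2\sigma$ and $\tau\leq3\sigma$, the automorphism $\theta$ extends to $M$ and $\tau$ extends to a normal trace on $M$.

The extension of $\theta$ is properly outer. Indeed, suppose that $y\neq0$ and $xy=y\theta(x)$ for all $x\in M$. Then $y^*y$ and $yy^*$ are central. So the polar part $v$ of $y$ is a unitary of $Mz$ for some central projection $z\neq0$, and $\theta(x)z=v^*xv$. The trace $\sigma(z\,\cdot\,)/\sigma(z)$ on $A$ is then $\theta$-invariant, and $\theta$ is inner in its GNS closure $Mz$. This contradicts strong outerness.

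Apply Lemma \ref{lem:local} to $\varphi:=\tau(b^{1/2}\,\cdot\,b^{1/2})$. Let $A_\omega$ denote the norm ultrapower of $A$. By \cite[Thm.\ 3.3]{KR14}, for a unital separable \Cstar-algebra with a faithful tracial state the natural map $A'\cap A_\omega\to M'\cap M^\omega$ is surjective. Hence $(u_n)$ lifts to a self-adjoint contraction in $A'\cap A_\omega$. A suitable entry $a$ of the lift is a self-adjoint contraction that satisfies $(i)$ and
$$h_a(\tau):=\tau\big(b\,(\theta(a)-a)^2\big)-\tau(b)>-\delta.$$

The functions $h_a$ are continuous and affine on $T(A)$. By compactness, there are finitely many such $a$, say $m$ of them, so that at every point of $T(A)$ one of the functions $h_a$ exceeds $-\delta$. The image of $T(A)$ in $\RR^m$ under these functions is compact, convex and disjoint from $(-\infty,-\delta]^m$. Separating the two sets by a hyperplane, we find a convex combination of the $h_a$ that exceeds $-\delta$ on all of $T(A)$. We can perturb its weights to dyadic rationals. Repeating elements accordingly gives $(ii)$.
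\end{proof}

The number $l$ is not bounded as $\F$ grows and $\delta$ shrinks. We therefore have to merge the $a_j$ with a loss that does not depend on $l$.

\begin{proposition}\label{prop:cstardisplacing}
If $\alpha$ is strongly outer, then $(A'\cap A^\omega,T_\omega,\alpha)$ is displacing, with $k_g=4$ and $c_g=1/128$ for all $g\neq e$.
\end{proposition}

\begin{proof}
Let $\theta:=\alpha_g$ with $g\neq e$. Fix a finite set $\F\subset A$, a positive $b\in A$ and $\delta>0$, and take $a_1,\ldots,a_l$ from Lemma \ref{lem:average}. We first work in $A^\omega$. The elements constructed below do not depend on the trace, so we fix $\tau\in T_\omega$ and write
$$\|x\|_b:=\|xb^{1/2}\|_{2,\tau}.$$

\emph{Step 1: from contractions to projections.} By (\ref{eq:mcduffA}) there are anticommuting symmetries $X,Z\in A'\cap A^\omega$. Put $Y:=iXZ$, $w_j:=(1-a_j^2)^{1/2}$ and $L:=2l$, and define
$$s_j:=a_jZ+w_jX,\qquad s_{l+j}:=Z\qquad(1\leq j\leq l).$$
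Each of $s_1,\ldots,s_L$ is a symmetry that anticommutes with $Y$. Let $p_i:=(1+s_i)/2$.

We have $s_jZ=a_j+w_jXZ$. By (\ref{eq:indep}), the elements $w_jXZ$ and $\theta(w_jXZ)$ are orthogonal to $A$ for the inner product defining $\|\cdot\|_b$. Since $Z$ commutes with $b$, it follows that
$$\|\theta(a_j)-a_j\|_b\leq\|\theta(s_jZ)-s_jZ\|_b\leq\|\theta(s_j)-s_j\|_b+\|\theta(Z)-Z\|_b.$$
Square this inequality, sum over $j$ and use Lemma \ref{lem:average} $(ii)$. The result is
\begin{equation}\label{eq:avproj}
\frac1L\sum_{i=1}^L\|\theta(p_i)-p_i\|_b^2\geq\frac1{16}\,(\tau(b)-\delta).
\end{equation}

\emph{Step 2: merging.} Let $\B\subset A^\omega$ be an invariant separable subalgebra containing $A$, $X$ and $Z$. Using (\ref{eq:mcduffA}) repeatedly, choose a copy $K_0$ of $M_L$ and copies $K_1,\ldots,K_L$ of $M_2$ in $\B'\cap A^\omega$ such that, for $i\neq j$, all translates of $K_i$ commute with all translates of $K_j$. Let $q_1,\ldots,q_L$ be the diagonal projections of $K_0$. For $i\geq1$, let $X_i,Z_i$ be anticommuting symmetries in $K_i$ and put $t_i:=(1+Z_i)/2$. Then
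\begin{equation}\label{eq:foursymm}
\Big(\sum_iq_is_i,\ Y\Big)\qquad\text{and}\qquad\Big(\sum_iq_iZ_i,\ \sum_iq_iX_i\Big)
\end{equation}
are two commuting pairs of anticommuting symmetries. By Lemma \ref{lem:average} $(i)$, their commutators with the elements of $\F$ have norm at most $2\delta$. They generate a copy of $M_4$ with minimal projection
$$p:=\frac14\Big(1+\sum_iq_is_i\Big)\Big(1+\sum_iq_iZ_i\Big)=\sum_{i=1}^Le_i\,p_i,\qquad e_i:=q_it_i.$$

Put $e_0:=\sum_jq_j(1-t_j)$ and $p_0:=0$. The projections $e_0,\ldots,e_L$ sum to $1$, and they and their translates commute with $\B$. By (\ref{eq:twoproj}), the formula
$$\tau_{ij}(x):=\tau(e_i\,\theta(e_j)\,x),\qquad x\in\B,\quad 0\leq i,j\leq L,$$
defines positive tracial functionals on $\B$. Expanding the square gives
\begin{equation}\label{eq:expand}
\|\theta(p)-p\|_b^2=\sum_{i,j=0}^L\tau_{ij}\big(b^{1/2}(\theta(p_j)-p_i)^2b^{1/2}\big),
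\end{equation}
in which every term is non-negative.

Fix $i\geq1$, and let $j\geq1$ be different from $i$. For $x\in\B$, the element $e_i\theta(q_j)x$ commutes with $\theta(K_j)$. So by (\ref{eq:indep}),
$$\tau_{ij}(x)=\tau\big(e_i\,\theta(q_j(1-t_j))\,x\big).$$
Summing over these $j$ and recalling the definition of $e_0$, we get $\sum_{j\neq0,i}\tau_{ij}\leq\tau_{i0}$. On the other hand, $\sum_{j\geq0}\tau_{ij}(x)=\tau(e_ix)=\tau(x)/(2L)$. Therefore
\begin{equation}\label{eq:mass}
\tau_{ii}+2\tau_{i0}\geq\frac1{2L}\,\tau\qquad\text{on }\B.
\end{equation}

Let $x_i:=b^{1/2}(\theta(p_i)-p_i)^2b^{1/2}$, so that $0\leq x_i\leq b$. The term $(i,i)$ of (\ref{eq:expand}) is $\tau_{ii}(x_i)$. Since $Y\in\B$ commutes with $b$ and $Yp_iY=1-p_i$, the term $(i,0)$ is
$$\tau_{i0}(b^{1/2}p_ib^{1/2})=\tfrac12\tau_{i0}(b)\geq\tfrac12\tau_{i0}(x_i).$$
Keeping only these terms, and using (\ref{eq:mass}) and (\ref{eq:avproj}), we obtain
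\begin{equation}\label{eq:merged}
\|\theta(p)-p\|_b^2\geq\frac1{8L}\sum_{i=1}^L\tau(x_i)\geq\frac1{128}\,(\tau(b)-\delta),\qquad\tau\in T_\omega.
\end{equation}

\emph{Step 3: diagonalization.} Now let $S\subset A'\cap A^\omega$ be invariant and separable, and let $b=(b_n)\in S$ with all $b_n\geq0$. Fix dense sequences in $A$ and in $S$, and represent the members of the latter by bounded sequences in $A$. Let $\F_n$ consist of the first $n$ members of the former and of the $n$-th entries of the first $n$ members of the latter.

Apply Steps 1 and 2 to $\F_n$, $b_n$ and $\delta=1/n$, and represent the four symmetries (\ref{eq:foursymm}) by sequences of self-adjoint contractions. By (\ref{eq:limittraces}) there is an index at which the entries have the following properties. They satisfy the relations among the four symmetries, and commute with $\F_n$, up to $3/n$ in $\|\cdot\|_{2,T(A)}$. They also satisfy (\ref{eq:merged}) up to $1/n$ for all $\tau\in T(A)$. As $n$ varies, the chosen entries define a copy of $M_4$ in $S'\cap A'\cap A^\omega$, with a minimal projection that satisfies (\ref{eq:displace}) for $c_g=1/128$.
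\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cstar}]
Assume $(1)$. The tracial $\Gamma$-algebra $(A'\cap A^\omega,T_\omega,\alpha)$ is saturated by Lemma \ref{lem:saturated}, McDuff by (\ref{eq:mcduffA}), and displacing by Proposition \ref{prop:cstardisplacing}. So $(2)$ follows from Theorem \ref{thm:abstract}.

Conversely, assume $(2)$. Let $g\neq e$, let $\tau\in T(A)$ be $\alpha_g$-invariant, and put $N:=\pi_\tau(A)''$. The natural map $A'\cap A^\omega\to N'\cap N^\omega$ commutes with $\alpha_g$, and it is injective on the simple algebra $(M_{2^\infty})^{\otimes\Gamma}$. Hence $\alpha_g$ acts non-trivially on $N'\cap N^\omega$, so it is not inner on $N$.
\end{proof}

\section{Applications to weak containment}\label{sec:weak}

In this section and the next, we consider trace preserving actions on tracial von Neumann algebras with separable predual.

\begin{definition}
An action $\gamma$ on $P$ is \textbf{weakly contained} in an action $\alpha$ on $M$, written $\gamma\prec\alpha$, if there is a trace preserving equivariant embedding of $P$ into $M^\omega$. Two actions are \textbf{weakly equivalent} if each is weakly contained in the other.
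\end{definition}

Equivalently, any finitely many joint moments of the translates of finitely many contractions in $P$ can be approximated by those of contractions in $M$. In particular $\prec$ is transitive. For abelian algebras it is the relation of \cite{Kec10}, see \cite{BK20}.

We give the set of actions of $\Gamma$ on $R$ the topology of pointwise convergence in $\|\cdot\|_2$, as in \cite{KLP10}. On $R$, weak containment then has a simple description.

\begin{lemma}\label{lem:closure}
Let $\gamma,\alpha$ be actions of $\Gamma$ on $R$. Then $\gamma\prec\alpha$ if and only if $\gamma$ lies in the closure of the conjugacy class of $\alpha$. In that case, there are unitaries $u_n\in R$ such that $\Ad u_n^*\circ\alpha_g\circ\Ad u_n\to\gamma_g$ for all $g\in\Gamma$.
\end{lemma}

\begin{proof}
If $\theta_n^{-1}\alpha_g\theta_n\to\gamma_g$ for all $g$, with $\theta_n\in\Aut(R)$, then $x\mapsto(\theta_n(x))$ is an equivariant embedding into $R^\omega$. Conversely, any two unital embeddings of $R$ into $R^\omega$ are unitarily conjugate, see, e.g., \cite[Introduction]{Pop14}. So an equivariant embedding has the form $x\mapsto(u_nxu_n^*)$ with unitaries $u_n\in R$. Equivariance says that $\Ad u_n^*\circ\alpha_g\circ\Ad u_n\to\gamma_g$ along $\omega$. The topology is metrizable, so we can pass to a convergent sequence.
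\end{proof}

From now on $\beta$ is the Bernoulli shift with base $R$, an outer action on $R^{\otimes\Gamma}\cong R$.

\begin{theorem}\label{thm:AW}
Let $\alpha$ be an outer action of a countable group $\Gamma$ on $R$. Then
\begin{itemize}
\item[$(1)$] $\beta\prec\alpha$. Thus $\beta$ is a least element for weak containment among outer actions on $R$, and it lies in the closure of the conjugacy class of every one of them.
\item[$(2)$] $\alpha\otimes\beta$ is weakly equivalent to $\alpha$. More precisely, the diagonal embedding $R\subset R^\omega$ extends to an equivariant embedding of $R\wtimes R^{\otimes\Gamma}$ into $R^\omega$.
\end{itemize}
\end{theorem}

\begin{proof}
The action $\alpha$ is centrally free, so Theorem \ref{thm:factors} gives an equivariant embedding $\pi:R^{\otimes\Gamma}\to R'\cap R^\omega$. Together with Lemma \ref{lem:closure}, this proves $(1)$. The trace of $R^\omega$ is the product trace on commuting subfactors, so $x\otimes y\mapsto x\,\pi(y)$ extends to the embedding in $(2)$. The relation $\alpha\prec\alpha\otimes\beta$ is trivial.
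\end{proof}

\begin{corollary}
The space of outer actions of $\Gamma$ on $R$ has a unique minimal non-empty closed subset invariant under conjugation, namely the closure of the conjugacy class of $\beta$ in this space. If $\Gamma$ is infinite, the Bernoulli shifts with bases $M_k$, $k\geq2$, and $R$ are all weakly equivalent.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:AW}, every non-empty closed invariant subset contains $\beta$. If $\Gamma$ is infinite, the Bernoulli shift with base $M_k$ is an outer action on $M_k^{\otimes\Gamma}\cong R$, and it embeds equivariantly into $\beta$.
\end{proof}

\begin{corollary}
Let $\alpha$ be an outer action of $\Gamma$ on $R$, and put $B:=R^{\otimes\Gamma}$.
\begin{itemize}
\item[$(1)$] The diagonal embedding of $R\rtimes_\alpha\Gamma$ into its ultrapower extends to a trace preserving embedding of $(R\wtimes B)\rtimes_{\alpha\otimes\beta}\Gamma$.
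\item[$(2)$] If $H,K\subset\Gamma$ are finite subgroups, then the subfactor $B^H\subset B\rtimes K$ embeds as a commuting square into the ultrapower of $R^H\subset R\rtimes K$.
\end{itemize}
\end{corollary}

\begin{proof}
The crossed product $R^\omega\rtimes\Gamma$ is contained in $(R\rtimes\Gamma)^\omega$, with the canonical trace. So $(1)$ follows from Theorem \ref{thm:AW} $(2)$. This embedding maps $B\rtimes K$ into $R^\omega\rtimes K=(R\rtimes K)^\omega$, and $B^H$ into $(R^\omega)^H=(R^H)^\omega$. It intertwines the trace preserving expectations, because each of them is the expectation onto the coefficient algebra followed by the average over $H$.
\end{proof}

\begin{remark}
If $\Gamma$ is not amenable, then the ultrapower of $\beta$ has no fixed points other than the scalars \cite{Jon83}. Thus the central sequence algebra of an outer action need not contain any non-trivial invariant element. The embeddings above therefore cannot come from absorbing an infinite tensor power of a model action, as they do in the amenable case.
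\end{remark}

\section{An example with the free group}\label{sec:example}

We show that Theorem \ref{thm:AW} $(1)$ does not extend to outer actions on arbitrary $\II_1$ factors.

Let $\Gamma=\FF_2$, and let $\Lambda$ be the normal closure of $\ZZ$ in $\ZZ*\Gamma=\FF_3$. The group $\Lambda$ is free on the conjugates of the generator of $\ZZ$ by the elements of $\Gamma$. Conjugation by $\Gamma$ permutes these free generators and defines the \emph{free Bernoulli shift} $\sigma$ on the $\II_1$ factor $L(\Lambda)\cong L(\FF_\infty)$. Non-trivial elements of $\FF_3$ have cyclic centralizers, and hence infinite $\Lambda$-conjugacy classes. So $L(\Lambda)$ has trivial relative commutant in $L(\Lambda)\rtimes\Gamma=L(\FF_3)$, and $\sigma$ is outer.

We need two known results. The first is due to Popa \cite[Thm.\ 0.1]{Pop14}: if $P$ is a $\II_1$ factor with separable predual, then $P^\omega$ contains a Haar unitary that is free from $P$. The second concerns the $1$-bounded entropy $h$, and is due to Hayes \cite[Sec.\ 1]{Hay18}. Let $N\subset P^\omega$ be diffuse and hyperfinite. If $P$ is generated by elements $x$ such that the $N$-$N$ bimodule $\overline{NxN}$ is disjoint from the coarse bimodule $L^2(N)\otimes L^2(N)$, then $h(P)\leq0$. On the other hand, $h(L(\FF_2))=\infty$.

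\begin{proposition}
No action of $\FF_2$ on a diffuse hyperfinite algebra is weakly contained in $\sigma$. In particular, $\sigma$ weakly contains no Bernoulli shift whose base is hyperfinite and different from $\CC$.
\end{proposition}

\begin{proof}
Let $P:=L(\Gamma)$, with canonical unitaries $u_g$, and let $v\in P^\omega$ be a Haar unitary free from $P$. The elements $u_gvu_g^*$, $g\in\Gamma$, are free Haar unitaries. Hence $\sigma$ is weakly contained in the inner action $\Ad u$ on $P$.

Suppose that an action on a diffuse hyperfinite algebra is weakly contained in $\sigma$. By transitivity, there is a diffuse hyperfinite $N\subset P^\omega$ normalized by all the $u_g$. The bimodule $\overline{Nu_gN}=L^2(N)u_g$ is disjoint from the coarse one. Indeed, the image of $u_g$ under a bimodule map into $L^2(N)\otimes L^2(N)$ is a Hilbert--Schmidt operator $\xi$ on $L^2(N)$ such that $\xi\xi^*$ commutes with $N$, and $\xi=0$ because $N$ is diffuse. Hayes' theorem gives $h(L(\FF_2))\leq0$, a contradiction.
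\end{proof}

\section{Conclusions}

Rokhlin towers require an amenable group, but the Bernoulli shift can be found in central sequence algebras for every countable group. We have seen that its presence characterizes central freeness on McDuff factors, and strong outerness on uniformly McDuff simple nuclear \Cstar-algebras. On the hyperfinite $\II_1$ factor this gives the analogues of the theorems of Ab\'ert--Weiss and Tucker-Drob. The example of Section \ref{sec:example} shows that free independence of translates, which Popa's technique provides in great generality, does not imply the tensor independence obtained here.

Some questions remain open. We do not know whether an action on a McDuff $\II_1$ factor that is outer, but not centrally free, must weakly contain the Bernoulli shift in a non-central way. Theorem \ref{thm:cstar} is a tracial statement, and we do not know when it has a counterpart in operator norm for non-amenable groups. Finally, one would like a version for subfactors whose standard invariant does not come from a group. There the successive copies used in Sections \ref{sec:sparse} and \ref{sec:commuting} should be expected to obey braided commutation relations, and a suitable substitute for the Bernoulli shift has first to be identified.

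\small
\begin{thebibliography}{CETWW21}

\bibitem[AW13]{AW13}
M.~Ab\'ert and B.~Weiss.
Bernoulli actions are weakly contained in any free action.
\emph{Ergodic Theory Dynam. Systems} 33 (2013), 323--333.

\bibitem[arX26a]{Class}
A classification theorem for amenable, strongly outer actions.
Preprint, arXiv:2612.11494.

\bibitem[arX26b]{Shades}
Uncountable many shades between sofic and hyperlinear groups.
Preprint, arXiv:2612.47048.

\bibitem[BK20]{BK20}
P.~J. Burton and A.~S. Kechris.
Weak containment of measure-preserving group actions.
\emph{Ergodic Theory Dynam. Systems} 40 (2020), 2681--2733.

\bibitem[Bro97]{Bro97}
A.~Z. Broder.
On the resemblance and containment of documents.
In \emph{Compression and Complexity of Sequences}, IEEE (1997), 21--29.

\bibitem[BV15]{BV15}
A.~Brothier and S.~Vaes.
Families of hyperfinite subfactors with the same standard invariant and prescribed fundamental group.
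\emph{J. Noncommut. Geom.} 9 (2015), 775--796.

\bibitem[CETWW21]{CETWW21}
J.~Castillejos, S.~Evington, A.~Tikuisis, S.~White and W.~Winter.
Nuclear dimension of simple \Cstar-algebras.
\emph{Invent. Math.} 224 (2021), 245--290.

\bibitem[Con75]{Con75}
A.~Connes.
Outer conjugacy classes of automorphisms of factors.
\emph{Ann. Sci. \'Ecole Norm. Sup.} 8 (1975), 383--419.

\bibitem[Con76]{Con76}
A.~Connes.
Classification of injective factors.
\emph{Ann. of Math.} 104 (1976), 73--115.

\bibitem[Fra25]{Fra25}
M.~Fr\k{a}czyk.
Infinitesimal containment and sparse factors of iid.
Preprint, arXiv:2512.09301.

\bibitem[GHV22]{GHV22}
E.~Gardella, I.~Hirshberg and A.~Vaccaro.
Strongly outer actions of amenable groups on $\Z$-stable nuclear \Cstar-algebras.
\emph{J. Math. Pures Appl.} 162 (2022), 76--123.

\bibitem[GS24]{GS24}
J.~Gabe and G.~Szab\'o.
The dynamical Kirchberg--Phillips theorem.
\emph{Acta Math.} 232 (2024), 1--77.

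\bibitem[Hay18]{Hay18}
B.~Hayes.
$1$-bounded entropy and regularity problems in von Neumann algebras.
\emph{Int. Math. Res. Not.} (2018), 57--137. arXiv:1505.06682.

\bibitem[Jon83]{Jon83}
V.~F.~R. Jones.
A converse to Ocneanu's theorem.
\emph{J. Operator Theory} 10 (1983), 61--63.

\bibitem[Kec10]{Kec10}
A.~S. Kechris.
\emph{Global aspects of ergodic group actions}.
Math. Surveys Monogr. 160, Amer. Math. Soc., 2010.

\bibitem[KLP10]{KLP10}
D.~Kerr, H.~Li and M.~Pichot.
Turbulence, representations, and trace-preserving actions.
\emph{Proc. London Math. Soc.} 100 (2010), 459--484.

\bibitem[KR14]{KR14}
E.~Kirchberg and M.~R{\o}rdam.
Central sequence \Cstar-algebras and tensorial absorption of the Jiang--Su algebra.
\emph{J. Reine Angew. Math.} 695 (2014), 175--214.

\bibitem[KST99]{KST99}
A.~S. Kechris, S.~Solecki and S.~Todorcevic.
Borel chromatic numbers.
\emph{Adv. Math.} 141 (1999), 1--44.

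\bibitem[MS14]{MS14}
H.~Matui and Y.~Sato.
$\Z$-stability of crossed products by strongly outer actions II.
\emph{Amer. J. Math.} 136 (2014), 1441--1496.

\bibitem[Ocn85]{Ocn85}
A.~Ocneanu.
\emph{Actions of discrete amenable groups on von Neumann algebras}.
Lecture Notes in Math. 1138, Springer, 1985.

\bibitem[Pop14]{Pop14}
S.~Popa.
Independence properties in subalgebras of ultraproduct $\II_1$ factors.
\emph{J. Funct. Anal.} 266 (2014), 5818--5846. arXiv:1308.3982.

\bibitem[Pop21]{Pop21}
S.~Popa.
On the vanishing cohomology problem for cocycle actions of groups on $\II_1$ factors.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem[SW24]{SW24}
G.~Szab\'o and L.~Wouters.
Dynamical McDuff-type properties for group actions on von Neumann algebras.
\emph{J. Inst. Math. Jussieu} 23 (2024). arXiv:2301.11748.

\bibitem[Tak03]{Tak03}
M.~Takesaki.
\emph{Theory of operator algebras III}.
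Springer, 2003.

\bibitem[TD15]{TD15}
R.~D. Tucker-Drob.
Weak equivalence and non-classifiability of measure preserving actions.
\emph{Ergodic Theory Dynam. Systems} 35 (2015), 293--336.

\end{thebibliography}

\end{document}
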